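# Hardness of (1+ε)-Approximating the Alignment of Three or More Strings via Indexing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $k\ge3$ there is an $\varepsilon>0$ such that $(1+\varepsilon)$-approximating the longest common subsequence of $k$ binary strings of length $n$ requires $n^{k-1-o(1)}$ time, unless the Strong Exponential Time Hypothesis fails. The same bound holds for the shortest common supersequence of binary strings, and for median and center edit distance over $k+2$ letters. Over larger constant alphabets, it holds for approximating the longest common subsequence within any prescribed constant factor. Approximation schemes can therefore save at most one power of $n$ over the classical dynamic program for the longest common subsequence. In particular, the recent almost-linear-time approximation scheme for the edit distance of two strings has no counterpart for three.

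Our reduction uses indexing, which Haeupler, Rubinstein, and Shahrasbi applied to speed up edit distance computations. We nest periodic indices so that the only useful freedom left to an alignment is a shift at each layer. These shifts then serve as the prover's messages in an interactive proof.

## 1 Introduction

Aligning several strings is a basic task in text processing and computational biology. For $k$ strings of length $n$, the common formulations have dynamic programs that run in $O_k(n^k)$ time. This is prohibitive even for small $k$, and a nearly optimal answer is usually as useful as an optimal one. We study how much of this running time an approximation scheme can save.

### 1.1 Alignment of Two Strings

Under the Strong Exponential Time Hypothesis (SETH), computing the edit distance or the longest common subsequence (LCS) of two strings exactly takes $n^{2-o(1)}$ time [BI15, ABW15, BK15]. Approximation has turned out to be much easier. Chakraborty et al. [CDGKS18] approximated edit distance within a constant factor in truly subquadratic time, and Andoni and Nosatzki [AN20] brought the exponent arbitrarily close to one. In 2026, Mao and Rubinstein [MR26] gave approximation schemes for both problems in quasi-strongly subquadratic time. A subsequent preprint of OpenAI [Ope26] gives a randomized $(1+\varepsilon)$-approximation of edit distance in $n^{1+o(1)}$ time for every fixed $\varepsilon$.

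### 1.2 Alignment of Three or More Strings

The exact problems are also well understood for more strings. LCS is NP-hard when $k$ is part of the input [Mai78], and it is W[1]-hard in $k$ over a fixed alphabet [Pie03]. Under SETH, $n^{k-o(1)}$ time is necessary for LCS over $O(k)$ letters [ABW15] and for median and center edit distance [HBGT20].

Less is known about approximation. Das and Saha [DS22] roughly halve the exponent. For instance, if the LCS has length $\lambda n$, they find a common subsequence of length about $\lambda^2n/2$ in $n^{k/2+O(1)}$ time. The inapproximability results of Jiang and Li [JL95] and of Bhangale, Chakraborty, and Kumar [BCK20] need both the number of strings and the alphabet to grow. To our knowledge, no previous result excluded even an almost-linear-time approximation scheme for every fixed number of strings over a fixed alphabet.

### 1.3 The Single-Witness Barrier

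In the exact lower bounds, a satisfying assignment improves the alignment in one short stretch. The optimum then changes by $o(n)$, which an approximation scheme need not detect. For a constant gap, the assignment has to improve the alignment along a constant fraction of the strings.

#### Gap amplification

The distributed PCP framework [ARW17, Rub18, KLM19] obtains gaps from communication protocols such as that of Aaronson and Wigderson [AW09]. It applies to problems in which a solution selects one item from each of several long lists. The work closest to ours is by Chen et al. [CGLRR19], who use interactive proofs to show hardness of approximating the largest LCS between a string from one list and a string from another. For a single LCS instance, this line of work shows that fast *deterministic* approximations would imply circuit lower bounds [AB17, AR18, CGLRR19]. It does not give hardness under SETH.

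One difficulty is the prover's choice of a message. If a gadget lists all possible messages and the alignment uses just one, then nearly all of the gadget is unmatched. The gain becomes negligible compared with the length of the strings.

#### Indexing

Haeupler, Rubinstein, and Shahrasbi [HRS19] attach a constant-size index symbol to every position of a string. The index restricts which blocks can profitably be matched, and they charge the exceptional blocks to unmatched symbols. Their two-layer construction repeats a short index inside each block of a longer one. The purpose there is a fast algorithm. Synchronization strings [HS17], which underlie that work, have also been used for alphabet reduction in LCS hardness [BCK20].

#### Shifts as messages

A repeated index fixes the alignment inside a period but allows shifts by whole periods. If there are many more periods than shifts of interest, choosing a shift wastes almost nothing. We use this freedom twice. The outermost shifts encode an assignment, which is then visible along the entire alignment. The inner shifts encode the messages of a prover who argues that the assignment is satisfying. The indices make all $k$ strings use the same verifier challenges.

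## 2 Our Results

The number of strings $k\ge3$ is a constant. Our main theorem concerns a version of LCS in which equality of symbols is replaced by a fixed relation.

**Definition 2.1 (Chains and $F$-Matchings).** A *chain* is a sequence of distinct $k$-tuples of integers that is non-decreasing in every coordinate. It is *strict* if it is increasing in every coordinate. For $F\subseteq\Gamma^k$, an *$F$-matching* of strings $X_1,\dots,X_k$ over $\Gamma$ is a chain of position tuples $(j_1,\dots,j_k)$, each with $(X_1[j_1],\dots,X_k[j_k])\in F$.

We call a family of CNF formulas *sparse* if the clause width is bounded and a formula with $\nu$ variables has $O(\nu)$ clauses.

**Theorem 2.2.** For every $k\ge3$ and $\rho\in(0,1)$, there are a finite alphabet $\Gamma$ and a relation $F\subseteq\Gamma^k$ with the following property. For any sparse family, a formula $\varphi$ with $\nu$ variables can be converted deterministically, in $2^{\nu/(k-1)+o(\nu)}$ time, into strings $X_1,\dots,X_k\in\Gamma^N$ with $N=2^{\nu/(k-1)+o(\nu)}$ such that:

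1. If $\varphi$ is satisfiable, there is a strict $F$-matching of size $(1-o(1))N$.
2. If $\varphi$ is unsatisfiable, every $F$-matching has size at most $\rho N$.

The alphabet and the relation do not depend on the width or density of the formulas. For this reason, a single approximation factor works for all $\delta$ in the theorems below.

### 2.1 Applications

All lower bounds apply even to estimating the optimal value. They hold for randomized algorithms if SETH is assumed for randomized algorithms.

**Theorem 2.3.** Assume SETH. For every $k\ge3$ there is an $\varepsilon>0$ such that, for every $\delta>0$, no $O(n^{k-1-\delta})$-time algorithm $(1+\varepsilon)$-approximates the length of the LCS of $k$ binary strings of length $n$. The same holds for the length of their shortest common supersequence.

Let $\mathrm{ED}$ denote edit distance with unit-cost insertions, deletions, and substitutions. The *median* and *center edit distances* of $Y_1,\dots,Y_k$ are $\min_Z\sum_i\mathrm{ED}(Z,Y_i)$ and $\min_Z\max_i\mathrm{ED}(Z,Y_i)$.

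**Theorem 2.4.** The lower bound of Theorem 2.3 also holds for the median and center edit distances of $k$ strings over an alphabet of size $k+2$.

The median edit distance of two strings is their edit distance. Thus the problem that has an almost-linear-time approximation scheme for two strings [Ope26] requires essentially quadratic time for three.

### 2.2 Other Results, Limitations, and Organization of the Paper

Larger alphabets give larger gaps with the same exponent.

**Theorem 2.5.** Assume SETH, and let $k\ge3$. For every $\delta>0$, neither of the following approximations to the LCS of $k$ strings can be computed in $O(n^{k-1-\delta})$ time:

1. Any given constant factor $C$, over an alphabet whose size depends only on $k$ and $C$.
2. A factor $2^{(\log n)^{1-\gamma}}$ for any given $\gamma\in(0,1)$, over alphabets of size $n^{o(1)}$.

The weaker Exponential Time Hypothesis (ETH) suffices to exclude parameterized approximation schemes.

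**Corollary 2.6.** Assume ETH. None of the problems in Theorems 2.3 and 2.4 has an approximation scheme with running time $T(k,\varepsilon)\,n^{o(k)}$, for any function $T$.

We do not determine where the optimal exponent for approximating LCS lies between $k-1$ and $k$. Also, the constant $\varepsilon$ that we obtain is very small and decreases with $k$.

Section 3 collects preliminaries. Section 4 constructs the indexed strings and proves Theorem 2.2. Section 5 proves Theorem 2.5. Section 6 reduces the alphabet and proves the remaining results.

## 3 Preliminaries and Notation

We write $[m]=\{0,\dots,m-1\}$. A chain in $[m]^k$ has at most $km$ tuples, because the sum of the coordinates increases at every step. If $k$ strings are cut into blocks, then the tuples of blocks visited by a chain also form a chain.

### 3.1 Hardness Hypotheses

We use the following standard consequences of the hypotheses [IP01] and the sparsification lemma [IPZ01].

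**Theorem 3.1.** Under SETH, for every $\delta>0$ there is a sparse family whose satisfiability cannot be decided in $O(2^{(1-\delta)\nu})$ time. Under ETH, there are $\delta_0>0$ and a sparse family whose satisfiability cannot be decided in $O(2^{\delta_0\nu})$ time.

We always assume that $\nu$ is sufficiently large for the family under consideration.

### 3.2 Synchronization Strings

We need two facts about $\eta$-synchronization strings: they can be constructed efficiently, and they match poorly with themselves.

**Theorem 3.2 ([HS17, Theorem 6.2] and [CHLSW19]).** For every fixed $\eta\in(0,1)$ and every $A$, one can deterministically construct in $\mathrm{poly}(A)$ time a string $S$ of length $A$, over an alphabet of size $O_\eta(1)$, with the following property. If $a_1<\dots<a_l$ and $b_1<\dots<b_l$ satisfy $S[a_j]=S[b_j]$ and $a_j\ne b_j$ for all $j$, then $l\le\eta A$.

The next definition extends this property to $k$ copies and to chains that need not be strict.

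**Definition 3.3 (Rigid Index).** A tuple $(\alpha_1,\dots,\alpha_k)$ of positions in a string $I$ is a *false match* if $I[\alpha_1]=\dots=I[\alpha_k]$ but the $\alpha_i$ are not all equal. A string $I$ of length $A$ is *$\sigma$-rigid* if every chain of false matches has size at most $\sigma A$.

**Lemma 3.4.** For every fixed $\sigma\in(0,1)$, a $\sigma$-rigid string of length $A$ over an alphabet of size $O_{k,\sigma}(1)$ can be constructed in $\mathrm{poly}(A)$ time.

*Proof.* Take $S$ from Theorem 3.2 with $\eta=\sigma/(2k)$, and set $I[\alpha]=(S[\alpha],\ \alpha\bmod\lceil1/\eta\rceil)$. Consider a chain of false matches.

If a tuple agrees with its predecessor in some coordinate, the two tuples carry the same symbol of $I$. Some other coordinate has then advanced by at least $1/\eta$. There are at most $k\eta A$ such tuples.

The remaining tuples form a strict chain, and each has $\alpha_i\ne\alpha_1$ for some $i\ge2$. For each $i$, Theorem 3.2 allows at most $\eta A$ of them. The total is less than $2k\eta A=\sigma A$. ∎

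## 4 Hardness of $F$-Matching via Nested Indexing

We first describe the construction informally. Each string is a sequence of periods, and each period contains one indexed block for every possible verifier challenge. Each block is again a sequence of periods, and this repeats for a constant number of layers.

Choosing which periods to align corresponds to a move of the prover. Passing through the blocks of the aligned periods averages over the verifier's challenge. At the last layer, $F$ tests whether the verifier accepts.

A prover message is a *difference* between positions, so no single string knows it. We therefore use a verifier that reads only a constant number of linear functions of the messages. Two strings can evaluate such functions on additive shares, as in proofs on secret-shared data [BBCGI19].

### 4.1 Encoding Information in Shifts

Vectors $u_1,\dots,u_k\in\{0,1\}^d$ are *orthogonal* if $\prod_i u_i[z]=0$ for every coordinate $z$. We modify the usual reduction from satisfiability to orthogonal vectors [Wil05] so that one satisfying assignment gives an entire diagonal of orthogonal tuples.

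**Lemma 4.1.** Given a sparse formula $\varphi$, there are $M=2^{\nu/(k-1)+o(\nu)}$ and polynomial-time computable maps $u_1,\dots,u_k:\mathbb Z_{\ge0}\to\{0,1\}^{\nu^2}$ such that:

1. If $\varphi$ is satisfiable, there are $x_1=0$ and $x_2,\dots,x_k\in[M]$ for which $u_1(y+x_1),\dots,u_k(y+x_k)$ are orthogonal for every $y\ge0$.
2. If $\varphi$ is unsatisfiable, $u_1(y_1),\dots,u_k(y_k)$ are never orthogonal.

*Proof.* Set $\beta=\lceil\log\log\nu\rceil$, $b=\lceil\nu/((k-1)\beta)\rceil$, and $M=2^{(\beta+1)b}$. After adding dummy variables, split the variables into groups of size $\beta$, named $(i,j)$ for $2\le i\le k$ and $j\in[b]$. Let $\mathrm{dig}_j(y)$ be digit $j$ of $y$ in base $2^{\beta+1}$. A tuple $(y_1,\dots,y_k)$ determines an assignment by giving group $(i,j)$ the $\beta$-bit value

$$\left\lfloor\frac{(\mathrm{dig}_j(y_i)-\mathrm{dig}_j(y_1))\bmod2^{\beta+1}}{2}\right\rfloor. \tag{1}$$

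If the clause width is at most $w$, each clause depends on at most $2w$ digits. Create one coordinate for each clause and each setting of those digits that falsifies it. In this coordinate, let $u_i(y)$ be $1$ exactly when $y$ has all the digits that the setting prescribes for $y_i$. The vectors are orthogonal exactly when assignment (1) satisfies $\varphi$, which proves item 2. There are $O(\nu)\cdot2^{2w(\beta+1)}\le\nu^2$ coordinates, and we pad with zeros.

For item 1, let $a_{i,j}\in[2^\beta]$ be the group values of a satisfying assignment. Let $x_i$ have digits $2a_{i,j}$. For every $y$, the digit difference in (1) between $y+x_i$ and $y$ is $2a_{i,j}$ plus a carry of $0$ or $1$. The floor removes the carry, so (1) equals $a_{i,j}$. ∎

For the inner layers we need a less compact encoding that is linear over $\mathbb F_2$.

**Lemma 4.2.** For $D\ge1$, let $B=\nu(2\nu D)^D$. There is a map $s:[B]\to\mathbb F_2^D$, computable in $\mathrm{poly}(\nu,D)$ time, with the following property. For every $m\in\mathbb F_2^D$ there is a shift $x\ge0$ such that at least $(1-2/\nu)B$ values $p\in[B]$ satisfy

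$$p+x\in[B]\qquad\text{and}\qquad s(p)+s(p+x)=m.$$

*Proof.* Put $Q=\nu D$ and work in base $2Q$. For $j\in[D]$, let $s(p)_j=1$ if digit $j$ of $p$ is at least $Q$, and $s(p)_j=0$ otherwise. Let $x$ have digits $m_jQ$.

Adding $x$ changes digit $j$, modulo $2Q$, by $m_jQ$ plus a carry of $0$ or $1$. This changes $s(p)_j$ by exactly $m_j$ whenever digit $j$ of $p$ is neither $Q-1$ nor $2Q-1$. At most a $D/Q=1/\nu$ fraction of the values $p$ have such an exceptional digit. Since $x<B/\nu$, at most a further $1/\nu$ fraction have $p+x\ge B$. ∎

### 4.2 A Protocol for Orthogonality

The following protocol is a form of sum-check [LFKN92]. It uses tensors in place of polynomials, in the spirit of Meir [Mei13] and the tensor test of [ALMSS98].

Let $R\ge k$ be a constant and $h=\lceil\nu^{2/R}\rceil$. Pad the vectors of Lemma 4.1 with zeros and regard them as arrays indexed by $[h]^R$. All arithmetic on arrays is over $\mathbb F_2$. For an array $G$ indexed by $[h]^k$ and for $r=(r_1,\dots,r_k)\in(\mathbb F_2^h)^k$, define

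$$\operatorname{tr}G=\sum_aG[a,\dots,a],\qquad G(r)=\sum_{a_1,\dots,a_k}G[a_1,\dots,a_k]\prod_i r_i[a_i].$$

Both expressions are linear in $G$. One copy of the protocol proceeds as follows.

- **Round 0.** The prover chooses $y_1,\dots,y_k\in[\nu M]$. The verifier draws uniform $c_1,\dots,c_R\in\mathbb F_2^h$. Set $v_i^0=u_i(y_i)$ for $i\ge2$, and set
$$v_1^0[z_1,\dots,z_R]=u_1(y_1)[z_1,\dots,z_R]\prod_{l=1}^R c_l[z_l].$$
The initial claim is $e_0=0$.
- **Round $j$, for $1\le j\le R$.** The prover sends an array $G_j$ indexed by $[h]^k$. The verifier draws a uniform $r_j=(r_{j,1},\dots,r_{j,k})\in(\mathbb F_2^h)^k$. Set $e_j=G_j(r_j)$ and
$$v_i^j[z]=\sum_a r_{j,i}[a]\,v_i^{j-1}[a,z]\qquad\text{for }z\in[h]^{R-j}.$$
- **Decision.** Each $v_i^R$ is now a single bit. The verifier accepts if
$$\operatorname{tr}G_j=e_{j-1}\ \text{ for }1\le j\le R,\qquad\text{and}\qquad e_R=\prod_i v_i^R. \tag{2}$$

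We run $t$ copies in parallel, with the same $y_1,\dots,y_k$ and independent challenges. The verifier accepts if all copies accept.

**Lemma 4.3.** If the prover chooses $y_1,\dots,y_k$ with orthogonal vectors, it can make the verifier accept with probability $1$. If $\varphi$ is unsatisfiable, every prover is accepted with probability at most $(1-2^{-(k+1)R})^t$.

*Proof.* In one copy, define

$$T_j=\sum_z\prod_i v_i^j[z],\qquad G_j^*[a_1,\dots,a_k]=\sum_z\prod_i v_i^{j-1}[a_i,z].$$

Then $\operatorname{tr}G_j^*=T_{j-1}$ and $G_j^*(r_j)=T_j$. Orthogonality gives $T_0=0$, so the *honest* prover, who sends $G_j^*$ in round $j$, always satisfies (2).

For soundness, note that a nonzero multilinear form in $m$ independent uniform vectors over $\mathbb F_2$ is nonzero with probability at least $2^{-m}$. This follows by fixing one argument at a time.

Call a copy *doomed* after round $j$ if $e_j\ne T_j$ or one of its first $j$ trace checks has failed. If $\varphi$ is unsatisfiable, $T_0$ is a nonzero multilinear form in $c_1,\dots,c_R$. Each copy is therefore doomed after round 0 with probability at least $2^{-R}$, independently of the others.

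Suppose a copy is doomed after round $j-1$. Once $G_j$ is sent, either a trace check has failed, or $\operatorname{tr}G_j=e_{j-1}\ne T_{j-1}$ and hence $G_j\ne G_j^*$. In both cases the copy is doomed after round $j$ with probability at least $2^{-k}$. Given the history and the prover's message, these events are independent across copies.

A copy that is doomed after round $R$ rejects. By backward induction, a history with $m$ doomed copies after round $j$ is accepted with probability at most $(1-2^{-k(R-j)})^m$. The induction step uses $\mathbb E(1-\theta)^{m'}\le(1-p\theta)^m$, where $m'$ counts the successes in $m$ independent trials of success probability at least $p$. Applying this inequality once more to round 0 proves the lemma. ∎

### 4.3 The Indexed Strings

In rounds $1,\dots,R$, the prover's message consists of $D=th^k$ bits. Take $B$ and $s$ from Lemma 4.2, and read $s(p)$ as a list of $t$ arrays. Put $B_0=\nu M$ and $B_1=\dots=B_R=B$.

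Each round uses at most $Rht$ random bits. We represent its challenge by a uniform element of $[A]$, where $A=2^{Rht}$, and ignore surplus bits. Let $I$ be a $\sigma$-rigid string of length $A$.

> **Algorithm 1: Construction of $X_i$**
>
> For each *address* $(p_0,\alpha_0,\dots,p_R,\alpha_R)$ with $p_j\in[B_j]$ and $\alpha_j\in[A]$, in lexicographic order:
>
> 1. Treat $p_0$ as $y_i$, and treat $\alpha_0,\dots,\alpha_R$ as the verifier's challenges.
> 2. For each copy, compute the bit $v_i^R$.
> 3. For each copy and each $1\le j\le R$, compute the bits $\operatorname{tr}H$ and $H(r_j)$, where $H$ is that copy's array in $s(p_j)$.
> 4. Append one symbol consisting of these $t(2R+1)$ bits and the index symbols $I[\alpha_0],\dots,I[\alpha_R]$.

A $k$-tuple of symbols belongs to $F$ if two conditions hold. First, the $k$ symbols agree on all $R+1$ index symbols. Second, (2) holds in every copy, where $v_i^R$ is read from the $i$th symbol, and $\operatorname{tr}G_j$ and $G_j(r_j)$ are obtained by adding the corresponding bits of the first two symbols. Thus $\Gamma$ and $F$ depend only on $k$, $R$, $t$, and the alphabet of $I$.

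### 4.4 Analysis

**Theorem 4.4.** If $th^k\le\nu^{1-\Omega(1)}$, then $A=2^{o(\nu)}$ and the strings have length $N=2^{\nu/(k-1)+o(\nu)}$. Given $I$, they can be constructed in $N\cdot\mathrm{poly}(\nu)$ time.

*Proof.* We have $N=\nu M\,B^RA^{R+1}$. Both $\log B=O(D\log\nu)$ and $\log A=Rht$ are $o(\nu)$. Each symbol takes polynomial time to compute. ∎

The next two proofs use the following terms. A *level-$j$ block* consists of all positions with a given address prefix $(p_0,\alpha_0,\dots,p_{j-1},\alpha_{j-1})$. Let $n_j$ be its length, so $n_0=N$ and $n_{R+1}=1$. For $j\le R$, fixing $p_j$ selects one of the block's $B_j$ *periods*. Each period consists of $A$ blocks of level $j+1$, so $n_j=B_jAn_{j+1}$.

A tuple of level-$j$ blocks, one from each string, is *consistent* if the blocks have the same $\alpha_0,\dots,\alpha_{j-1}$. Such a tuple determines a history of rounds $0,\dots,j-1$. Writing $p_l^{(i)}$ for the address entries in $X_i$, this history has $y_i=p_0^{(i)}$, and its message in round $l\ge1$ is $s(p_l^{(1)})+s(p_l^{(2)})$. By linearity, a consistent tuple of single positions has its symbols in $F$ exactly when the verifier accepts its history.

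**Theorem 4.5.** If $\varphi$ is satisfiable, there is a strict $F$-matching of size at least $(1-2/\nu)^{R+1}N$.

*Proof.* Take $x_1,\dots,x_k$ from Lemma 4.1. For each $y\in[B_0-M]$, align the periods numbered $y+x_i$ in the strings $X_i$. Inside these periods, align the level-1 blocks with equal $\alpha_0$.

Continue recursively. Given an aligned tuple of level-$j$ blocks with $1\le j\le R$, let $m$ be the honest prover's next message for its history. Let $x$ be the shift that Lemma 4.2 gives for $m$. For every $p$ satisfying the conclusion of that lemma, align period $p+x$ in the second block with period $p$ in all the other blocks. Inside these periods, align the blocks with equal $\alpha_j$.

Each step preserves strict order and retains at least a $1-2/\nu$ fraction of the positions. Every resulting tuple of positions is consistent and has an honest history that starts from orthogonal vectors. By Lemma 4.3, its symbols belong to $F$. ∎

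**Theorem 4.6.** There is a constant $K$, depending only on $k$ and $R$, such that if $\varphi$ is unsatisfiable, every $F$-matching has size at most

$$K\left((1-2^{-(k+1)R})^t+\sigma\right)N.$$

*Proof.* For a history $\pi$, let $\operatorname{val}(\pi)$ be the largest acceptance probability that a prover can achieve from $\pi$. Define $K_{R+1}=1$ and $K_j=k(K_{j+1}+k)$. We show by downward induction that any $F$-matching inside a consistent tuple of level-$j$ blocks with history $\pi$ has size at most

$$K_j(\operatorname{val}(\pi)+\sigma)\,n_j. \tag{3}$$

For $j=R+1$, this follows from the definition of $F$.

Let $j\le R$. The matching visits at most $kB_j$ tuples of periods. Fix one such tuple. It determines a prover move $m$ in round $j$. The level-$(j+1)$ block tuples that the matching visits inside it are of two kinds.

1. *Consistent tuples.* There is at most one for each challenge $\alpha\in[A]$. The average of $\operatorname{val}(\pi,m,\alpha)$ over $\alpha$ is at most $\operatorname{val}(\pi)$. By induction, these tuples contribute at most $AK_{j+1}(\operatorname{val}(\pi)+\sigma)n_{j+1}$ in total.
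2. *Inconsistent tuples.* Since $F$ requires equal index symbols, their values of $\alpha_j$ form a chain of false matches of $I$. There are at most $\sigma A$ of them, and each contributes at most $kn_{j+1}$.

Adding the two contributions and multiplying by $kB_j$ gives (3). The theorem follows from the case $j=0$ and Lemma 4.3, with $K=K_0$. ∎

### 4.5 Proof of Theorem 2.2

Take $R=4k$, so that $h^k=O(\sqrt\nu)$, and let $K$ be the constant of Theorem 4.6. Set $\sigma=\rho/(2K)$, and choose a constant $t$ with $(1-2^{-(k+1)R})^t\le\rho/(2K)$. Take $I$ from Lemma 3.4.

The parameters $R$ and $t$ and the alphabet of $I$ depend only on $k$ and $\rho$. The same is therefore true of $\Gamma$ and $F$. Theorem 4.4 gives the length and running time, Theorem 4.5 gives item 1, and Theorem 4.6 gives item 2. ∎

## 5 Larger Gaps over Larger Alphabets

To pass from $F$-matchings to common subsequences, we express $F$ through set intersection. Let $g=|F|$ and $f=(k+1)g$.

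**Lemma 5.1.** There are sets $S_i(a)\subseteq\{1,\dots,f\}$ of size $g$, for $1\le i\le k$ and $a\in\Gamma$, such that $\bigcap_iS_i(a_i)$ has one element if $(a_1,\dots,a_k)\in F$ and is empty otherwise.

*Proof.* Identify $\{1,\dots,f\}$ with the disjoint union of $F$ and $k$ padding sets of size $g$. Let $S_i(a)$ contain the tuples of $F$ whose $i$th entry is $a$, together with enough elements of the $i$th padding set to reach size $g$. The only possible common element is the tuple $(a_1,\dots,a_k)$ itself. ∎

**Proof of Theorem 2.5.** Replace each symbol $a$ of $X_i$ by the elements of $S_i(a)$ in increasing order. The new strings have length $n=gN$ and use at most $f$ letters.

A strict $F$-matching gives a common subsequence of the same size. Conversely, each letter of a common subsequence comes from a position tuple whose symbols are in $F$. By Lemma 5.1, no tuple supplies two letters. A common subsequence therefore gives an $F$-matching of the same size.

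For item 1, apply Theorem 2.2 with $\rho=1/(2C)$. A $C$-approximation then decides whether $\varphi$ is satisfiable. If it runs in $O(n^{k-1-\delta})$ time, where we may assume $\delta<1$, the total time is

$$2^{(1-\delta/(k-1))\nu+o(\nu)}. \tag{4}$$

This holds for every sparse family, contradicting Theorem 3.1.

For item 2, run Algorithm 1 with $R=\lceil8k/\gamma\rceil$, $t=\lceil\nu^{1-\gamma/2}\rceil$, and the $0$-rigid index $I[\alpha]=\alpha$. Since $th^k=O(\nu^{1-\gamma/4})$, Theorem 4.4 applies. The quantities $|\Gamma|$, $g$, and $f$ are all $2^{o(\nu)}$, as is the time needed to list the sets $S_i(a)$. Hence $n=2^{\nu/(k-1)+o(\nu)}$ and the alphabet has size $n^{o(1)}$.

By Theorems 4.5 and 4.6, the two cases differ by a factor $2^{\Omega(\nu^{1-\gamma/2})}$, which exceeds $2^{(\log n)^{1-\gamma}}$. We again obtain (4). ∎

## 6 Alignment over Small Alphabets

In this section, $X_1,\dots,X_k$ are the strings of Theorem 2.2 with $\rho=1/4$. In particular, $f$ and $g$ depend only on $k$.

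Each reduction below produces strings of a common length $n=\Theta(N)$. The optimum is at most $kn$, and its ranges in the satisfiable and unsatisfiable cases are separated by $\Omega(N)$. The implied constants depend only on $k$. A $(1+\varepsilon)$-approximation therefore decides satisfiability for some $\varepsilon=\varepsilon(k)>0$, and (4) gives the claimed lower bound. It remains to prove the separations.

### 6.1 Binary Cells

Set $W=16k(k+1)f^2$ and $\Lambda=(f+2)W$. For $S\subseteq\{1,\dots,f\}$ with indicator bits $b_1,\dots,b_f$, define

$$\operatorname{cell}(S)=0^W\,1^W\,0^{b_1}\,1^W\,0^{b_2}\cdots1^W\,0^{b_f}\,1^W.$$

The initial $0^W$ is the *frame*. The factors $1^W$ are the *spacers*, numbered $0,\dots,f$. The frame and spacers form the *skeleton*, which has length $\Lambda$. The optional zero between spacers $\tau-1$ and $\tau$ is *data zero $\tau$*.

Suppose that each of $Y_1,\dots,Y_k$ is a concatenation of $N$ cells. Fix a common subsequence together with its embeddings. A cell of $Y_1$ is *anchored* if it has a partner cell in every other string such that, for each $0\le\tau\le f$, some letter of the subsequence lies in spacer $\tau$ of all $k$ cells. We fix one such letter and call it *anchor $\tau$*.

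The following lemma adapts the projection and budget argument of [HRS19].

**Lemma 6.1.** If the common subsequence has length at least $(\Lambda-kf)N$, then all but at most $N/(4f)$ cells of $Y_1$ are anchored.

*Proof.* Each string has length at most $(\Lambda+f)N$, so at most $k(k+1)fN$ symbols are unmatched in total. The *projection* of a cell of $Y_1$ into $Y_i$ is the shortest substring containing all symbols matched to that cell. Different cells have disjoint projections.

Let the *budget* of a cell be the number of unmatched symbols in the cell and in its $k-1$ projections. At most $4k(k+1)fN/W=N/(4f)$ cells have budget at least $W/4$. We show that any other cell is anchored.

At least two zeros of its frame are matched. All ones between their images in $Y_i$ are unmatched, so there are fewer than $W$ of them. The number of ones between any two zeros of $Y_i$ is a multiple of $W$, so there are none. Since data zeros are isolated, the two images lie in one frame. Take the cell of this frame as the partner in $Y_i$.

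In each string, number the ones consecutively, starting after the chosen frame. For a matched one in our cell, its number and that of its image differ by less than $W/4$. Indeed, only unmatched ones in the cell or its projection contribute to the difference.

The middle half of spacer $\tau$ has $W/2$ symbols, so it contains a matched one. All images of that one lie in spacer $\tau$ of the partner cells. ∎

Two observations will be used repeatedly. First, between anchors $\tau-1$ and $\tau$, each string contains only ones and possibly its data zero $\tau$. Second, the anchored cells and their partners form a chain in $[N]^k$. If $\varphi$ is unsatisfiable, at most $N/4$ tuples of this chain point to symbols of $X_1,\dots,X_k$ that are in $F$.

**Lemma 6.2.** Let $Y_i$ be obtained from $X_i$ by replacing each symbol $a$ with $\operatorname{cell}(S_i(a))$. If $\varphi$ is unsatisfiable, any embedded common subsequence of length at least $(\Lambda-kf)N$ uses at most $N/2$ data zeros of $Y_1$.

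*Proof.* By Lemma 6.1, the cells that are not anchored contain at most $N/4$ data zeros. If data zero $\tau$ of an anchored cell is used, its images are data zero $\tau$ in every partner cell. By Lemma 5.1, the corresponding symbol tuple is in $F$, and there is only one such $\tau$ for this cell. Anchored cells thus contribute at most another $N/4$. ∎

### 6.2 Common Subsequences and Supersequences

**Proof of Theorem 2.3.** *Subsequences.* Use the strings of Lemma 6.2, which have length $(\Lambda+g)N$. If $\varphi$ is satisfiable, each tuple of the strict $F$-matching contributes a skeleton and one common data zero. The LCS then has length at least $(\Lambda+1-o(1))N$.

If $\varphi$ is unsatisfiable, a longest common subsequence still has length at least $\Lambda N$, so Lemma 6.2 applies. It uses at most $\Lambda N$ skeleton symbols and at most $N/2$ data zeros of $Y_1$. Its length is therefore at most $(\Lambda+\frac12)N$.

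*Supersequences.* Now form $Y_i$ by replacing each symbol $a$ with $\operatorname{cell}(\{1,\dots,f\}\setminus S_i(a))$. For a symbol tuple in $F$, the $k$ cells all lack the same data zero, so they have a common supersequence of length $\Lambda+f-1$.

If $\varphi$ is satisfiable, use these supersequences along the strict $F$-matching, and insert the $o(N)$ remaining cells unchanged in their proper places. The result has length at most $(\Lambda+f-1+o(1))N$.

Suppose that $\varphi$ is unsatisfiable, and embed the strings in a shortest common supersequence $Z$. We have $\Lambda N\le|Z|\le(\Lambda+f)N$, because $N$ cells with all data zeros present form a common supersequence. Each embedding therefore misses at most $fN$ positions of $Z$. The positions used by all $k$ embeddings form a common subsequence of length at least $(\Lambda-kf)N$, to which we apply Lemma 6.1.

Consider an anchored cell whose symbol tuple is $(a_1,\dots,a_k)$, and let $\tau\in\{1,\dots,f\}\setminus\bigcap_iS_i(a_i)$. Some string has a zero between anchors $\tau-1$ and $\tau$, and hence so does $Z$. This zero is not the image of a skeleton symbol of $Y_1$. Different cells and different values of $\tau$ give different positions of $Z$. Therefore

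$$|Z|\ge\Lambda N+f\left(N-\frac N{4f}\right)-\frac N4=\left(\Lambda+f-\frac12\right)N.$$

Both problems have the required separation. ∎

### 6.3 Median and Center Edit Distance

**Proof of Theorem 2.4.** Take the strings $Y_i$ of Lemma 6.2. Obtain $Y_i'$ by replacing every data zero of $Y_i$ with a new letter $\#_i$. We call these letters *private*. Each string contains exactly $gN$ private symbols.

Suppose that $\varphi$ is satisfiable. Build $Z$ from one skeleton for each tuple of the strict $F$-matching. In each skeleton, insert one private letter at the location of the tuple's common data zero, using $\#_1,\dots,\#_k$ in rotation.

Turning this piece of $Z$ into the corresponding cell of $Y_i'$ takes $g-1$ insertions, plus one substitution if the inserted letter is not $\#_i$. The cells outside the matching cost $o(N)$. Hence

$$\mathrm{ED}(Z,Y_i')\le\left(g-\frac1k+o(1)\right)N\qquad\text{for every }i. \tag{5}$$

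Now suppose that $\varphi$ is unsatisfiable. We claim that every string $Z$ satisfies

$$E:=\sum_i\mathrm{ED}(Z,Y_i')\ge\left(kg-\frac12\right)N. \tag{6}$$

We may assume $E\le kgN$. Fix optimal alignments from $Z$ to the strings $Y_i'$. Consider the positions of $Z$ that are aligned to a symbol in every string, by a match or a substitution, and whose $k$ aligned symbols are equal when private letters are read as $0$. These positions define a common subsequence of $Y_1,\dots,Y_k$.

A symbol of $Y_1'$ outside this subsequence is either inserted, or aligned to a position of $Z$ that some alignment deletes or substitutes. The subsequence therefore has length at least $|Y_1|-E\ge(\Lambda-kf)N$.

Call a position of $Z$ *special* if it is aligned to a private symbol in all $k$ strings. Each special position belongs to the subsequence and uses a data zero of $Y_1$. By Lemma 6.2, there are at most $N/2$ special positions.

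We now charge private symbols to edit operations.

- A private symbol produced by an insertion or substitution is charged to that operation.
- Any other private symbol $\#_i$ is matched to a position of $Z$ holding $\#_i$. No other string matches that position exactly. If the position is not special, some other alignment deletes it or substitutes a non-private letter for it, and we charge that operation.

No operation is charged twice, and at most one private symbol per special position is left uncharged. Thus $E\ge kgN-N/2$, which proves (6).

By (5) and (6), the median edit distance is at most $(kg-1+o(1))N$ in the satisfiable case and at least $(kg-\frac12)N$ otherwise. The corresponding bounds for the center edit distance are $(g-\frac1k+o(1))N$ and $(g-\frac1{2k})N$. ∎

**Proof of Corollary 2.6.** Take $\delta_0$ and the sparse family from the ETH part of Theorem 3.1. Suppose that such an approximation scheme exists. Fix $k$ so large that $\delta_0(k-1)/2$ exceeds both $1$ and the exponent of $n$ in the scheme's running time. Running the scheme with $\varepsilon=\varepsilon(k)$ on the corresponding instance above decides satisfiability in $2^{\delta_0\nu/2+o(\nu)}$ time, a contradiction. ∎
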